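# Breaking the ln 4 Barrier for Steiner Tree

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic polynomial-time $(\ln 4-\frac1{384}+\varepsilon)$-approximation algorithm for the Steiner tree problem in general graphs. We also prove that the integrality gap of the hypergraphic relaxation is at most $\ln 4-\frac1{384}<1.3837$. The best previous bounds were $\ln4+\varepsilon$, from 2010, and $\ln 4\approx1.3863$, from 2012. The algorithm is a non-oblivious local search. It leaves small parts of its witness tree undecided, and after an exchange it repairs them to recover gain that the usual harmonic potential misses.

## 1. Introduction

In the Steiner tree problem we are given a connected graph $G$ with nonnegative rational edge costs and a set $R$ of $n\ge2$ terminals. We seek a cheapest tree containing $R$. Its cost is OPT. We write HYP for the value of the hypergraphic LP relaxation, defined in Section 2.

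**Previous results.** Zelikovsky [Z93] first beat the factor 2. A sequence of combinatorial algorithms led to the factor $1.55$ of Robins and Zelikovsky [RZ05].

- Byrka, Grandoni, Rothvoß and Sanità [BGRS13] obtained the factor $\ln4+\varepsilon$ in 2010.
- Goemans, Olver, Rothvoß and Zenklusen [GORZ12] proved $\mathrm{OPT}\le\ln4\cdot\mathrm{HYP}$.
- Traub and Zenklusen [TZ22] recovered both bounds by local search.

To our knowledge neither bound has been improved; see [PT26] for a recent account. Better factors are known for special classes: $73/60+\varepsilon$ for quasi-bipartite instances [BGRS13, GORZ12], and $991/732+\varepsilon$ for Steiner-claw-free instances [HJS23]. Approximation better than $96/95$ is NP-hard [CC08].

**New result.** Throughout, let
$$\alpha=\ln4-\tfrac1{384}<1.3837 .$$

**Theorem 1.**

(a) For every fixed $\varepsilon>0$, a deterministic polynomial-time algorithm finds a Steiner tree of cost at most $(\alpha+\varepsilon)\,\mathrm{HYP}\le(\alpha+\varepsilon)\,\mathrm{OPT}$.

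(b) Every instance satisfies $\mathrm{OPT}\le\alpha\cdot\mathrm{HYP}$.

**Idea and credit.** Our approach loosely parallels the way Tong and Xu [TX26] break the $\sqrt3$ barrier for weighted 3-set packing. They observe that the barrier of a non-oblivious local search is specific to its objective. A configuration that is tight for the potential can still have gain under a second objective. They keep this residual gain in the analysis and recover it through small, mutually compatible repairs.

We likewise look for residual gain in the local search of [TZ22], which uses the witness trees of [BGRS13] and the harmonic potential of [GORZ12]. Our second objective is the harmonic potential of a *different witness tree for the same solution*. The bound $\ln 4$ comes from averaging over witness trees, so it can be tight only when they tie. An exchange can break such a tie, and switching to the better witness tree then lowers the potential at no cost. Unlike [TX26], we interleave these repairs with the search and credit their value to the potential in advance.

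The main obstacle is that one exchange may delete two symmetric edges at once, leaving the tie intact. We overcome it by leaving the witness tree undecided inside small gadgets. An allocation lemma (Lemma 2) distributes an LP solution among the gadgets *before* they are decided. A local inequality (Lemma 7) then shows that simultaneous deletions cannot destroy the gain on average.

Apart from textbook facts, the only outside result we use is the Borchers–Du theorem, stated below.

**Notation.** We write $z^+=\max\{z,0\}$ and $H(q)=\sum_{i=1}^q1/i$, with $H(0)=0$. We assume $\mathrm{OPT}>0$, since the other case is trivial.

## 2. The relaxation and an allocation lemma

For a finite set $U$, let $\mathcal P(U)$ be the set of vectors $x\ge0$, indexed by the nonempty subsets of $U$, such that
$$\sum_Qx_Q\,(|Q\cap W|-1)^+\le|W|-1\quad(\emptyset\ne W\subseteq U),\qquad\text{with equality for }W=U.\tag{1}$$
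Singleton coordinates do not affect (1), but it is convenient to allow them.

For $Q\subseteq R$, let $\operatorname{cost}(Q)$ be the minimum cost of a tree in $G$ containing $Q$. Define
$$\mathrm{HYP}_k=\min\Big\{\sum_Qx_Q\operatorname{cost}(Q):\ x\in\mathcal P(R),\ x_Q=0\text{ unless }2\le|Q|\le k\Big\},$$
and put $\mathrm{HYP}=\mathrm{HYP}_n$. Taking $x_R=1$ shows $\mathrm{HYP}\le\mathrm{OPT}$. The usual formulation [W98, GORZ12] allows only full components. Its value is at least HYP, so Theorem 1 also holds for that formulation.

A *hypertree* on $U$ is a family of subsets of $U$, each of size at least two, whose element–set incidence graph is a tree.

Borchers and Du [BD97] proved that, for every $k\ge 2$ and every $Q$, there is a connected hypergraph on $Q$ with hyperedges $Q_i$ of size at most $k$ and
$$\sum_i\operatorname{cost}(Q_i)\le\big(1+1/\lfloor\log_2k\rfloor\big)\operatorname{cost}(Q).$$
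By shrinking hyperedges we may take it to be a hypertree. Replacing each $Q$ in an LP solution by such a hypertree preserves (1). Hence
$$\mathrm{HYP}_k\le\big(1+1/\lfloor\log_2k\rfloor\big)\,\mathrm{HYP}.\tag{2}$$

### Allocations

A set $D$ of edges of a tree $T$ *separates* a vertex set $Q$ if every component of $T-D$ contains exactly one vertex of $Q$. In that case $|D|=|Q|-1$.

Let $\mathcal C$ be a hypertree on $U$ and let $\emptyset\neq Q\subseteq U$. A *$Q$-allocation* is a family of nonempty sets $Z_C\subseteq C$, one for each $C\in\mathcal C$, such that:

- each $u\in Q$ lies in $Z_C$ for every $C\ni u$;
- each $u\notin Q$ lies in $Z_C$ for all but exactly one $C\ni u$.

Allocations have the following **gluing property**. Suppose a tree $T$ on $U$ is the union of spanning trees $T_C$ of the sets $C$. If $D_C$ separates $Z_C$ in $T_C$ for every $C$, then $\bigcup_CD_C$ separates $Q$ in $T$.

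To see this, orient each forest $T_C-D_C$ toward $Z_C$. In the union, vertices of $Q$ have out-degree 0 and all others have out-degree 1. A tree with out-degrees at most 1 has exactly one sink.

**Lemma 2 (allocation).** Let $\mathcal C$ be a hypertree on $U$ and let $x\in\mathcal P(U)$. One can choose a random $Q$-allocation $(Z_C(Q))_C$ for every $Q$ so that, for each $C\in\mathcal C$, the vector
$$x^C_Z=\sum_Qx_Q\Pr[Z_C(Q)=Z]$$
belongs to $\mathcal P(C)$.

*Proof.* We use induction on $|\mathcal C|$. If $\mathcal C=\{U\}$, take $Z_U(Q)=Q$. Otherwise split $\mathcal C$ into two smaller hypertrees, on sets $U_1$ and $U_2$ with $U_1\cap U_2=\{r\}$.

*Step 1: orient $x$ toward $r$.* This is the passage to the directed relaxation; compare [PV03]. We claim that each $Q$ can be given a random *sink* $\sigma(Q)\in Q$ such that
$$\sum_{Q\ni u}x_Q\Pr[\sigma(Q)\ne u]=\mathbf 1[u\ne r]\qquad(u\in U).\tag{3}$$
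This is a transportation problem. Each $Q$ sends $x_Q$ units to its elements, and $u$ must receive $b(u)=\sum_{Q\ni u}x_Q-\mathbf 1[u\ne r]$.

The equality in (1) gives $b(U)=\sum_Qx_Q$. For nonempty $W$, the inequality in (1) gives
$$b(W)\le\sum_Qx_Q|Q\cap W|-(|W|-1)\le\sum_{Q:\,Q\cap W\ne\emptyset}x_Q .$$
Taking complements, $b(W)\ge\sum_{Q\subseteq W}x_Q\ge0$ for all $W$. This is Hall's condition, so the claim follows. Sets with $x_Q=0$ get arbitrary sinks.

*Step 2: split $Q$.* For $i=1,2$, define
$$(Q_i,\sigma_i)=\begin{cases}(Q\cap U_i,\ \sigma(Q))&\text{if }\sigma(Q)\in U_i,\\ ((Q\cap U_i)\cup\{r\},\ r)&\text{otherwise.}\end{cases}$$
Both sets are nonempty. If $r\in Q$, both contain $r$. If $r\notin Q$, exactly one does. Hence a $Q_1$-allocation and a $Q_2$-allocation together form a $Q$-allocation.

Put $x^i_Z=\sum_Qx_Q\Pr[Q_i=Z]$. We check (1) for $x^i$ and $W\subseteq U_i$.

If $r\notin W$, then $Q_i\cap W=Q\cap W$, so the constraint is inherited from $x$.

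Suppose $r\in W$, and consider $Q$ with $x_Q>0$. By (3), if $r\in Q$ then $\sigma(Q)=r$ almost surely. Therefore
$$(|Q_i\cap W|-1)^+\le|(Q_i\setminus\{\sigma_i\})\cap W|=|(Q\setminus\{\sigma(Q)\})\cap W|,$$
with equality when $W=U_i$. Take expectations and sum with weights $x_Q$. By (3), the right side becomes $|W|-1$.

Thus $x^i\in\mathcal P(U_i)$, and we apply the induction hypothesis on both sides. ∎

The next statement is a form of the uniform-removal lemmas of [BGRS13, GORZ12].

**Corollary 3.** Let $T$ be a tree on $U$ and let $x\in\mathcal P(U)$. There are random sets $D(Q)$ separating $Q$ in $T$ such that $\sum_Qx_Q\Pr[e\in D(Q)]=1$ for every edge $e$ of $T$.

*Proof.* Apply Lemma 2 with the edges of $T$ as hyperedges, and put $D(Q)=\{e:Z_e(Q)=e\}$. The gluing property gives separation. The equality in (1), for the two-element set $e$, gives the stated sum. ∎

## 3. Configurations and the potential

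We work with trees $S$ whose vertices are the terminals and some *Steiner nodes*. Each Steiner node is a copy of a vertex of $G$. Repeated copies, and copies of terminals, are allowed. The cost $c(e)$ of an edge is the distance in $G$ between its ends. Such a tree yields a Steiner tree in $G$ of cost at most $c(S)$.

### Pointed trees

In a *pointed tree*, every Steiner node points along one incident edge. Following pointers from any Steiner node must lead to a terminal, called its *home*. A terminal is its own home and has an empty pointer path.

Edges that carry no pointer are *core edges*. Contracting all pointer edges gives a tree on $R$ whose edges are the core edges. This is the *witness tree*.

The *witness set* of a core edge $e$ is $W(e)=\{e\}$. For a pointer edge $e$, the set $W(e)$ consists of the core edges that have an endpoint whose pointer path uses $e$. The harmonic potential is
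$$\Phi(S)=\sum_ec(e)\,H(|W(e)|).$$
For a set $D$ of core edges, put $\Phi(S-D)=\sum_ec(e)H(|W(e)\setminus D|)$.

If no Steiner node is a leaf, every witness set is nonempty. Indeed, among the nodes whose pointer path uses $e$, one farthest from $e$ is incident with a core edge.

### Gadgets

A *full gadget* consists of three Steiner nodes $v,a,b$ of degree three, arranged as on the left. A *half gadget* consists of two Steiner nodes $v,a$ of degree three, arranged as on the right, where $b$ is a terminal.

```
         p                    p
         |                    |
         v                    v
       /   \                /   \
      a     b              a     b (terminal)
     / \   / \            / \
   a1  a2 b1  b2        a1  a2
```

The outside neighbours of a gadget are its *ports*. They are $p,a_1,a_2,b_1,b_2$ for a full gadget and $p,a_1,a_2,b$ for a half gadget.

The ports $a_i$ and $b_i$ are *lower ports*. The edge joining a lower port $i$ to the gadget is its *port edge*, and $c_i$ denotes its cost. The edges $va$ and $vb$ are the *middle edges*.

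A *resolution* of a gadget makes each of its nodes point to one of its two children in the picture. A full gadget has eight resolutions and a half gadget has four.

### Configurations

A *configuration* consists of a tree $S$ without Steiner leaves, a family of vertex-disjoint gadgets, and a pointer for each Steiner node outside the gadgets. The latter nodes are called *fixed*. We require:

- **(C1)** No port is a gadget node. The pointer path of each fixed node reaches a terminal through fixed nodes only.
- **(C2)** The pointer paths of the lower ports, taken over all gadgets, are pairwise edge-disjoint.

Choosing a resolution $K_g$ for every gadget $g$ gives a pointed tree $S_K$, with witness sets $W_K(\cdot)$. Our potential is
$$\Psi(S)=\mathbb E_K\,\Phi(S_K)-\sum_g\Theta_g,\qquad\Theta_g=\frac1{96}\sum_{i\text{ lower port of }g}c_i,$$
where the $K_g$ are independent and uniform. Witness sets have between $1$ and $n-1$ elements, so
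$$\tfrac{95}{96}\,c(S)\le\Psi(S)\le H(n)\,c(S).\tag{4}$$

The next lemma adds gadgets to the random marking of [BGRS13].

**Lemma 4.** For every $Q\subseteq R$ with $|Q|\ge2$, there is a configuration $F_Q$ with terminal set $Q$ such that $\Psi(F_Q)\le\alpha\operatorname{cost}(Q)$. For bounded $|Q|$ it can be found in deterministic polynomial time.

*Proof.* Take a cheapest tree containing $Q$. By copying vertices, adding zero-cost edges and shortcutting, we may assume that its leaves are exactly $Q$ and that all other nodes have degree three. If $|Q|=2$, it is a single core edge and we are done.

Otherwise root the tree at a terminal, and call the root's neighbour the *top node*. Let each Steiner node point to one of its two children, independently and uniformly. Label the Steiner nodes as follows.

- The top node independently gets label $0,1,2$ with probabilities $\frac14,\frac14,\frac12$.
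- A Steiner child of a label-0 node gets label 1.
- A Steiner child of a label-1 node gets label 2.
- A Steiner child of a label-2 node gets label 2 if its parent points to it, and label 0 otherwise.

A node's pointer is independent of its own label. By induction, every label has distribution $(\frac14,\frac14,\frac12)$.

Each label-0 node with at least one Steiner child forms a gadget together with its Steiner children. Erase the pointers of all gadget nodes.

Every port is a terminal or has label 2. Every fixed node points to a terminal or to a label-2 node. This gives (C1). Pointer paths go downward, and the parent of a lower port is not fixed. So the paths of distinct lower ports are disjoint, which gives (C2).

The labels are determined by the top label and the pointers of label-2 nodes. Conditional on the labels and the fixed pointers, the erased pointers are therefore independent and uniform. Hence $\mathbb E\Psi$ equals the expected value of $\Phi$ before erasing, minus $\mathbb E\sum_g\Theta_g$.

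Fix an edge $e$, and let $v_1,\dots,v_h$ be the Steiner nodes above it, from the bottom up. Let $J\ge 0$ be maximal such that $v_1,\dots,v_J$ all point toward $e$. Then $|W(e)|=J+1$, and so
$$\mathbb E\,H(|W(e)|)=\sum_{i=0}^h\frac{2^{-i}}{i+1}\le\ln4 .$$
If $h\le1$, this sum is at most $5/4<\alpha$. If $h\ge2$, then $e$ is a port edge whenever $v_2$ has label 0, which has probability $1/4$. In that case the coefficient of $c(e)$ in $\mathbb E\Psi$ is at most $\ln4-\frac14\cdot\frac1{96}=\alpha$.

Thus $\mathbb E\Psi\le\alpha\operatorname{cost}(Q)$. For bounded $|Q|$, a cheapest tree is computable in polynomial time, and we try all $3\cdot2^{|Q|-2}$ outcomes. ∎

## 4. The algorithm

Fix an integer $k\ge2$ and a rational $\theta\in(0,1)$. There are two kinds of moves.

**Resolving a gadget.** Choose a resolution of one gadget and declare its nodes fixed.

**Exchange.** Choose $Q\subseteq R$ with $2\le|Q|\le k$, and a set $D$ of edges that separates $Q$ in $S$. Resolve the gadgets whose nodes are incident with $D$. The move is allowed only if all edges of $D$ are then core edges. Delete $D$, add $F_Q$ with new Steiner nodes, and repeatedly delete Steiner leaves.

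Both moves produce configurations. Resolving a gadget does not change any existing pointer path. An exchange produces a tree because $D$ separates $Q$, and $D$ contains no pointer edge.

A Steiner leaf is a fixed node whose only edge is its own pointer edge. That edge has an empty witness set, and the leaf is not a port. Deleting it therefore affects neither the gadgets nor the potential.

**Algorithm.** Start with a minimum spanning tree on $R$ in the shortest-path metric. Repeat:

1. If resolving some gadget strictly decreases $\Psi$, do so.
2. Otherwise, if some exchange decreases $\Psi$ by at least $\theta\,c(S)/n$, perform it.
3. Otherwise, return $S$.

Call a configuration *stable* if Step 1 does not apply. The main estimate is the following.

**Proposition 5.** Let $S$ be stable, and let $x\in\mathcal P(R)$ be supported on sets of size between $2$ and $k$. For each $Q$ in the support there is a random exchange using $Q$, with result $S^Q$, such that
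$$\sum_Qx_Q\,\mathbb E\big[\Psi(S)-\Psi(S^Q)\big]\ \ge\ c(S)-\sum_Qx_Q\Psi(F_Q).$$

We prove it in the next two sections.

## 5. The residual gain of a gadget

### 5.1 Notation

Fix a configuration and a gadget $g$ in it. Suppose first that $g$ is full.

Write a resolution of $g$ as $K=(s,t)$. Here $s$ is the lower port reached from $v$ by following pointers, and $t$ is the lower port pointed to on the other side. Let $s'$ and $t'$ be their siblings. The resolution $(t,s)$ differs from $(s,t)$ only in the pointer of $v$.

The ports have distinct homes because $S$ is a tree. We identify ports with their homes when discussing witness trees. Under $K=(s,t)$ the gadget has four core edges:

| name | edge of $S$ | ends in the witness tree |
|---|---|---|
| $P$ | $pv$ | $p,\ s$ |
| $M$ | middle edge on the side of $t$ | $s,\ t$ |
| $A$ | port edge of $s'$ | $s,\ s'$ |
| $B$ | port edge of $t'$ | $t,\ t'$ |

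They form a spanning tree $T_K$ on the ports. The three pointer edges have these witness sets:

- the middle edge on the side of $s$ has $\{P,M\}$;
- the port edge of $s$ has $\{P,M,A\}$;
- the port edge of $t$ has $\{M,B\}$.

For a lower port $i$, let $\ell_i$ be the cost of the middle edge on its side. Let $E_i$ consist of its port edge and the edges of its pointer path. The *territory* of $g$ consists of its middle edges and all its sets $E_i$. By (C1) and (C2), the territories of distinct gadgets are disjoint.

The witness set of $f\in E_i$ consists of the witnesses of the port edge of $i$, together with some number $j_f$ of core edges outside $g$. For the port edge itself, $j_f=0$.

These outside witnesses do not depend on any resolution. By (C2), another gadget can contribute to $W(f)$ only through its port $p$, and it then contributes exactly its edge $P$. For the same reason, changing the resolution of $g$ changes witness sets only inside the territory of $g$.

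Define
$$\gamma_i(m)=\sum_{f\in E_i}\frac{c(f)}{j_f+m},\qquad\kappa_i=\gamma_i(2)-\gamma_i(3),\qquad\lambda_i=\gamma_i(1)-\gamma_i(2).$$
Comparing term by term, and using $j_f=0$ for the port edge, we get
$$\kappa_i\ge c_i/6,\qquad\lambda_i\ge\kappa_i+c_i/6.\tag{5}$$

**Half gadgets.** We use the same notation, with resolutions $(a_i,b)$ and $(b,a_i)$. Put $E_b=\emptyset$, $c_b=0$ and $\ell_b=c(vb)$. The edge $A$ is absent when $s=b$, and $B$ is absent when $t=b$. Everything below covers both types of gadget unless stated otherwise.

Up to a constant independent of all resolutions, the territory of $g$ contributes
$$\varphi(s,t)=\ell_s/2+\gamma_s(2)+\gamma_s(3)+\gamma_t(2)\tag{6}$$
to $\Phi$. Put
$$\eta_K=\varphi(K)-\min\varphi\ \ge0,\qquad\Gamma_g=\mathbb E_K\,\eta_K .$$
Resolving $g$ in the best way changes $\Psi$ by $\Theta_g-\Gamma_g$. Hence
$$\Gamma_g\le\Theta_g\quad\text{in a stable configuration.}\tag{7}$$

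Finally, for $K=(s,t)$ define
$$\Delta_K=\varphi(s,t)-\varphi(t,s),\qquad\tau_K=\Delta_K+\kappa_s-\kappa_t+c_t/6 .$$
By the definition of $\eta_K$ and by (5),
$$\Delta_K\le\eta_K,\qquad\tau_K\le\Delta_K+\kappa_s.\tag{8}$$

### 5.2 Repairs

For a resolution $K=(s,t)$ of $g$ and a set $D$ of its core edges, define
$$\beta_g(K,D)=\begin{cases}\tau_K^+&\text{if }D=\{A\},\\ (\tau_K-c_t/6)^+&\text{if }D=\{A,B\},\\ \kappa_s\,\mathbf 1\big[|D\cap\{P,M,A\}|\ge2\big]+\lambda_t\,\mathbf 1\big[\{M,B\}\subseteq D\big]&\text{otherwise.}\end{cases}$$

The **repair rule** replaces $(s,t)$ by $(t,s)$ if one of the first two cases holds and $\beta_g(K,D)>0$. Otherwise it keeps $(s,t)$. The edges of $D$ remain core edges, since a repair changes only the pointer of $v$.

The next lemma shows that the gains of different gadgets add up, whatever else is deleted at the same time.

**Lemma 6.** Let $K=(K_g)_g$ resolve all gadgets, and let $D$ be any set of core edges of $S_K$. Let $D_g$ be the part of $D$ among the core edges of $g$. Obtain $K'$ by applying the repair rule to every pair $(K_g,D_g)$. Then
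$$\Phi(S_K)-\Phi(S_{K'}-D)\ \ge\ \sum_fc(f)\frac{|W_K(f)\cap D|}{|W_K(f)|}+\sum_g\beta_g(K_g,D_g).$$

*Proof.* For an edge $f$, write
$$q=|W_K(f)|,\qquad d=|W_K(f)\cap D|,\qquad q'=|W_{K'}(f)\setminus D|.$$
Call $H(q)-H(q')-d/q$ the *surplus* of $f$. We must show that the total surplus, weighted by cost, is at least $\sum_g\beta_g$.

If the repairs leave the witness set of $f$ unchanged, then $q'=q-d$. Its surplus is
$$\sum_{h=0}^{d-1}\Big(\frac1{q-h}-\frac1q\Big).$$
This is nonnegative, and it is at least $\frac1{q-1}-\frac1q$ when $d\ge2$. In particular, edges outside all territories have nonnegative surplus.

*An unrepaired gadget.* Every edge in its territory has nonnegative surplus. If two of $P,M,A$ are deleted, each $f\in E_s$ has $q=j_f+3$ and $d\ge2$, so $E_s$ contributes at least $\kappa_s$. If $M$ and $B$ are deleted, each $f\in E_t$ has $q=j_f+2$ and $d\ge2$, so $E_t$ contributes at least $\lambda_t$. If $D_g$ is $\{A\}$ or $\{A,B\}$, then $\beta_g=0$, because no repair was made. In all cases the territory contributes at least $\beta_g$.

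*A repaired gadget.* Here $D_g$ is $\{A\}$ or $\{A,B\}$. Witness sets change only on the middle edges, on $E_s$ and on $E_t$.

- The middle edge on the side of $s$ has $(q,d,q')=(2,0,1)$. The other has $(q,d,q')=(1,0,2)$. Together they contribute $(\ell_s-\ell_t)/2$.

- For $f\in E_s$ we have $q=j_f+3$, $d\ge1$ and $q'=q-d-1$. The difference $H(q)-H(q')$ has $d+1$ terms. Each is at least $1/q$, and one equals $1/(q-1)$. So the surplus is at least $1/(j_f+2)$, and $E_s$ contributes at least $\gamma_s(2)$.

- For $f\in E_t$ we have $q=j_f+2$ and $q'=q-d+1$. If $d=0$, the surplus is $-1/(q+1)$. If $d\ge1$, it is at least $(d-1)/q-d/q=-1/q$. So $E_t$ contributes at least $-\gamma_t(2)$. When $D_g=\{A\}$, the port edge of $t$ has $q=2$ and $d=0$, which improves this bound by $c_t/6$.

By (6),
$$(\ell_s-\ell_t)/2+\gamma_s(2)-\gamma_t(2)=\Delta_{K_g}+\kappa_s-\kappa_t=\tau_{K_g}-c_t/6 .$$
So the territory contributes at least $\beta_g$ in both cases. Summing over the disjoint territories proves the lemma. ∎

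### 5.3 Simultaneous deletions

In this subsection $K$ again ranges over the resolutions of a single gadget $g$.

**Lemma 7.** Let $Z$ be a set of at least two ports. For each resolution $K$, let $D_K$ be any set separating $Z$ in $T_K$. Then
$$\mathbb E_K\,\beta_g(K,D_K)\ \ge\ \mathbb E_K\big[\tau_K\mathbf 1[A\in D_K]\big]-(|Z|-2)\,\Gamma_g .$$

*Proof.* Put $\delta_K=\tau_K\mathbf 1[A\in D_K]-\beta_g(K,D_K)$. We must prove
$$\sum_K\delta_K\le(|Z|-2)\sum_K\eta_K.\tag{9}$$
The definition of $\beta_g$ and (8) give three bounds, which cover all cases.

- **(i)** If $A\notin D_K$ or $D_K=\{A\}$, then $\delta_K\le0$.
- **(ii)** If $D_K$ contains $A$ and at least one of $P,M$, then $\delta_K\le\tau_K-\kappa_s\le\Delta_K\le\eta_K$.
- **(iii)** If $D_K=\{A,B\}$, then $\delta_K\le\min\{c_t/6,\ \Delta_K+\kappa_s\}$.

If $|Z|=2$, every $D_K$ is a single edge, and (9) follows from (i). If $|Z|\ge3$ and no $D_K$ equals $\{A,B\}$, then $\delta_K\le\eta_K$ for every $K$, and (9) follows again.

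So suppose some $D_K$ equals $\{A,B\}$. Then the gadget is full and $|Z|=3$. Deleting $A$ and $B$ isolates $s'$ and $t'$, so $Z$ contains a lower port from each side. Up to symmetry there are two cases.

**Case 1: $Z=\{a_2,b_1,b_2\}$.** Fix $j\in\{1,2\}$ and consider the four resolutions involving $b_j$.

- For $K=(a_2,b_j)$ we have $Z=\{s,t,t'\}$. This forces $D_K=\{M,B\}$, so $\delta_K=-\lambda_{b_j}$.
- For $K=(b_j,a_2)$ we have $Z=\{s,s',t\}$. This forces $D_K=\{A,M\}$, so $\delta_K\le\eta_K$.
- For $K=(a_1,b_j)$, bounds (i)–(iii) give $\delta_K\le\eta_K+c_{b_j}/6$.
- For $K=(b_j,a_1)$, bounds (i)–(iii) give $\delta_K\le\eta_K+\kappa_{b_j}$.

By (5), $c_{b_j}/6+\kappa_{b_j}-\lambda_{b_j}\le0$. Summing over $j$ gives (9).

**Case 2: $Z=\{a_2,b_2,p\}$.** Six of the resolutions are handled directly.

- For $K=(a_2,b_2)$ and $K=(b_2,a_2)$ we have $Z=\{s,t,p\}$. This forces $D_K=\{P,M\}$, so the two values of $\delta_K$ sum to $-\kappa_{a_2}-\kappa_{b_2}$.
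- For $K=(a_2,b_1)$ and $K=(b_2,a_1)$ we have $s'\notin Z$. Hence $A\notin D_K$ and $\delta_K\le0$.
- For $K=(a_1,b_2)$ and $K=(b_1,a_2)$ we have $t'\notin Z$. Hence $B\notin D_K$ and $\delta_K\le\eta_K$.

The remaining resolutions are $(a_1,b_1)$ and $(b_1,a_1)$. Name them $L=(s,t)$ and $\bar L=(t,s)$ so that $\Delta_L\ge0$. By (i)–(iii) and (5),
$$\delta_L\le\max\{\Delta_L,\kappa_t\},\qquad\delta_{\bar L}\le\big(\min\{\kappa_s,\ \kappa_t-\Delta_L\}\big)^+ .$$
If $\Delta_L\ge\kappa_t$, then $\delta_L+\delta_{\bar L}\le\Delta_L\le\eta_L$, and (9) follows.

Otherwise $\delta_L+\delta_{\bar L}\le\kappa_{a_1}+\kappa_{b_1}$. Therefore
$$\sum_K\delta_K\le N+\eta_{(a_1,b_2)}+\eta_{(b_1,a_2)},\qquad N=\kappa_{a_1}-\kappa_{a_2}+\kappa_{b_1}-\kappa_{b_2}.\tag{10}$$
Write $d_a(m)=\gamma_{a_1}(m)-\gamma_{a_2}(m)$, and define $d_b(m)$ likewise. Since $\ell_{a_1}=\ell_{a_2}$ and $\ell_{b_1}=\ell_{b_2}$, formula (6) gives
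$$\begin{aligned}\eta_{(a_1,b_1)}+\eta_{(a_2,b_1)}-2\eta_{(a_1,b_2)}&=2d_b(2)-d_a(2)-d_a(3),\\ \eta_{(b_1,a_1)}+\eta_{(b_2,a_1)}-2\eta_{(b_1,a_2)}&=2d_a(2)-d_b(2)-d_b(3).\end{aligned}$$
The right sides add up to $d_a(2)-d_a(3)+d_b(2)-d_b(3)=N$. Substitute this expression for $N$ into (10). Each $\eta_K$ then has coefficient at most 1. Since all $\eta_K$ are nonnegative, (9) follows. ∎

Next we show that these gains pay for the credit $\Theta_g$, which is lost when $g$ is resolved.

**Lemma 8.** Suppose $\Gamma_g\le\Theta_g$. Let $C$ be the set of ports of $g$, and let $y\in\mathcal P(C)$. For each resolution $K$, let $D_K(Z)$ be the random sets that Corollary 3 gives for $T_K$ and $y$. Then
$$\sum_Zy_Z\,\mathbb E\,\beta_g\big(K,D_K(Z)\big)\ \ge\ \Theta_g\sum_{|Z|\ge2}y_Z ,$$
where the expectation is over uniform $K$ and over $D_K(Z)$.

*Proof.* Let $Y=\sum_{|Z|\ge2}y_Z$. The equality in (1) gives
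$$\sum_{|Z|\ge2}y_Z(|Z|-2)=|C|-1-Y\ge0 .$$
Singletons $Z$ have $D_K(Z)=\emptyset$ and contribute nothing. For each $K$ in which $A$ exists, $\sum_Zy_Z\Pr[A\in D_K(Z)]=1$. By Lemma 7, the left side is therefore at least
$$\mathbb E_K\big[\tau_K\mathbf 1[A\text{ exists}]\big]-(|C|-1-Y)\,\Gamma_g.\tag{11}$$

For a full gadget, $|C|=5$ and $A$ always exists. The quantity $\Delta_K+\kappa_s-\kappa_t$ changes sign when $s$ and $t$ are swapped. Hence
$$\mathbb E_K\tau_K=\mathbb E_K[c_t/6]=\frac1{24}\sum_ic_i=4\Theta_g .$$

For a half gadget, $|C|=4$, and the first term of (11) is
$$\frac14\sum_{i=1}^2\big(\Delta_{(a_i,b)}+\kappa_{a_i}\big)\ \ge\ \frac14\sum_{i=1}^2\Big(\frac{c_{a_i}}6-\eta_{(b,a_i)}\Big)\ \ge\ 4\Theta_g-\Gamma_g .$$

In both cases (11) is at least $4\Theta_g-(4-Y)\Gamma_g$. Since $Y\le4$ and $\Gamma_g\le\Theta_g$, this is at least $Y\Theta_g$. ∎

## 6. Proof of Proposition 5

**Cells.** Associate with $S$ the following subsets of $R$, called *cells*:

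- for each gadget, the set of homes of its ports;
- for each core edge not incident with a gadget node, the pair of homes of its ends.

The cells form a hypertree on $R$. Indeed, their incidence graph is obtained from the tree $S$ by contracting the pointer edges of fixed nodes, contracting each gadget to a vertex, and subdividing the core edges of the second kind.

Apply Lemma 2 to this hypertree and to $x$. Let $x^g$ be the resulting vector on the cell of gadget $g$. For each resolution $K_g$, apply Corollary 3 to $T_{K_g}$ and $x^g$.

**The random exchange.** Given $Q$, proceed as follows.

1. Draw the $Q$-allocation $(Z_C)_C$, and write $Z_g$ for its set in the cell of $g$. Call $g$ *hit* if $|Z_g|\ge2$.
2. Independently draw a uniform resolution $K_g$ for every gadget.
3. For each gadget, draw $D_g$ from the distribution of $D_{K_g}(Z_g)$, using independent randomness. Let $D$ consist of all the sets $D_g$, together with the core edge of every two-element cell $C$ with $Z_C=C$.
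4. Apply the repair rule to obtain $K'$. Resolve each hit gadget by $K'_g$, and leave the other gadgets unresolved.
5. Delete $D$, add $F_Q$, and prune Steiner leaves. The result is $S^Q$.

By the gluing property, $D$ separates $Q$ in the witness tree of $S_K$, and hence in $S$. A gadget is hit exactly when $D_g\neq\emptyset$. All edges of $D$ are core edges under $K'$. So this is an allowed exchange.

**Deletion rates.** The allocation is independent of $K$. Consequently, for every fixed $K$ and every core edge $e$ of $S_K$,
$$\sum_Qx_Q\Pr[e\in D\mid K]=1.\tag{12}$$
For gadget edges this is Corollary 3. For the other edges it is the equality in (1) on a two-element cell.

**Change in potential.** The configuration $S^Q$ is determined by the allocation and by the pairs $(K_g,D_g)$ of the hit gadgets. Conditional on these data, the resolutions $K'_g=K_g$ of the other gadgets are still independent and uniform.

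Adding $F_Q$ changes no old witness set, because pointer paths stop at terminals. It follows that
$$\mathbb E\big[\Psi(S)-\Psi(S^Q)\big]=\mathbb E\big[\Phi(S_K)-\Phi(S_{K'}-D)\big]-\sum_g\Theta_g\Pr[g\text{ is hit}]-\Psi(F_Q).$$

Apply Lemma 6 to the first term, multiply by $x_Q$, and sum over $Q$. Conditioning on $K$ and using (12), we get
$$\sum_Qx_Q\,\mathbb E\sum_fc(f)\frac{|W_K(f)\cap D|}{|W_K(f)|}=\sum_fc(f)=c(S).$$

The terms belonging to a gadget $g$ add up to
$$\sum_Zx^g_Z\,\mathbb E\,\beta_g\big(K_g,D_{K_g}(Z)\big)-\Theta_g\sum_{|Z|\ge2}x^g_Z .$$
This is nonnegative by (7) and Lemma 8.

The only remaining term is $-\sum_Qx_Q\Psi(F_Q)$. This proves the proposition. ∎

## 7. Proof of Theorem 1

**Termination and running time.** The initial terminal spanning tree has $\Psi(S)=c(S)\le2\,\mathrm{OPT}$. By (4), we always have $\Psi(S)\ge\frac{95}{96}\mathrm{OPT}$. Also by (4), every exchange performed multiplies $\Psi$ by at most $1-\theta/(nH(n))$. Step 1 never increases $\Psi$. So there are $O(\theta^{-1}n\log n)$ exchanges.

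Each exchange creates fewer than $k$ Steiner nodes and fewer than $k$ gadgets. Each gadget is resolved at most once. Hence the size of $S$ and the total number of moves are polynomial.

The witness set of an edge depends on the resolution of at most one gadget. So $\Psi$ can be computed exactly in polynomial time. An exchange is specified by $Q$, at most $k-1$ edges, and at most $k-1$ resolutions. For fixed $k$, all moves can be enumerated in polynomial time. The algorithm is deterministic and solves no linear program.

**Guarantee.** Let $S$ be the output, and let $x$ attain $\mathrm{HYP}_k$. The equality in (1) gives $\sum_Qx_Q\le n-1$. The configuration $S$ is stable, and every exchange decreases $\Psi$ by less than $\theta c(S)/n$. Proposition 5 and Lemma 4 give
$$\theta\,c(S)\ \ge\ c(S)-\alpha\,\mathrm{HYP}_k,\qquad\text{that is,}\qquad c(S)\le\frac{\alpha}{1-\theta}\,\mathrm{HYP}_k.\tag{13}$$

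For part (a), choose constants $k$ and $\theta$ with
$$\frac{\alpha\,(1+1/\lfloor\log_2k\rfloor)}{1-\theta}\le\alpha+\varepsilon ,$$
and combine (13) with (2).

For part (b), take $k=n$. The algorithm still terminates, so (13) gives $\mathrm{OPT}\le\alpha\,\mathrm{HYP}/(1-\theta)$. Letting $\theta\to0$ completes the proof. ∎
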